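\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fix}{Fix}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\calH}{\mathcal H}
\newcommand{\calI}{\mathcal I}
\newcommand{\ve}{\varepsilon}

\title{The first Betti number of finite index subgroups of $\IA_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F28 (20J06, 22D55)}
\keywords{Automorphisms of free groups; IA-automorphisms; Virtual Betti number; Property (T)}

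\begin{document}

\begin{abstract}
Let $\IA_n$ be the group of automorphisms of the free group $F_n$ that act trivially on its abelianization. We prove that, for all sufficiently large $n$, every finite index subgroup of $\IA_n$ has the same first rational homology as $\IA_n$. In particular, no such subgroup maps onto a non-abelian free group. The proof establishes property (T) for a family of infinite index subgroups of $\Aut(F_n)$ that contain the commutator subgroup of $\IA_n$.
\end{abstract}

\maketitle

\section{Introduction}
The automorphism group of a free group is compared with an arithmetic group through the exact sequence
$$1\to \IA_n\to \Aut(F_n)\to \GL_n(\Z)\to 1 .$$
The kernel $\IA_n$ is finitely generated by a theorem of Magnus \cite{Mag35}, and its abelianization is
$$H_1(\IA_n;\Z)\cong \Hom\big(\Z^n,\textstyle\bigwedge^2\Z^n\big),$$
see e.g.\ \cite{Kaw05}. A basic question about this group is whether its first Betti number can grow on passing to a subgroup of finite index. For $n=2,3$ it can grow without bound, see Example~\ref{ex:small}.

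For $\Aut(F_n)$ itself the corresponding question is settled by Kazhdan's property (T), which was proved for $n=5$ in \cite{KNO19}, for $n\geq 6$ in \cite{KKN21} and for $n=4$ in \cite{Nit20}. This does not answer the question for $\IA_n$, which has infinite index and infinite abelianization. The strongest result known to us is due to Ershov and He \cite{ErHe18}. They show that $\IA_n/[N,N]$ is nilpotent if $N$ contains the term $\gamma_j\IA_n$ of the lower central series, where either $j=2$ and $n\geq4$, or $n\geq 8j-4$. If such an $N$ has finite index, it follows that $N$ and $\IA_n$ have the same first Betti number. See \cite{PaSu12,CEP22} for related finiteness results, and \cite{Put18} for finite index subgroups of the Torelli group that contain the Johnson kernel. All of these results concern subgroups that arise from nilpotent quotients.

We remove this restriction in large rank. We show in Theorem~\ref{th:main} that there is an absolute constant $n_0$ such that
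$$H_1(N;\Q)\cong H_1(\IA_n;\Q),\qquad\text{and hence}\qquad b_1(N)=\frac{n^2(n-1)}{2},$$
for every $n\geq n_0$ and \emph{every} finite index subgroup $N$ of $\IA_n$. Our argument gives no numerical value for $n_0$.

Section~\ref{sec:known} lists the results that we quote. In Section~\ref{sec:stable} we consider a free group with finitely many marked letters and infinitely many unmarked ones. We show that, in an affine isometric action on a Hilbert space, a point fixed by the automorphisms of the unmarked letters can be replaced by a point fixed by their normal closure modulo the marked letters, in a sense made precise in Theorem~\ref{th:stable}. In Section~\ref{sec:finite} we return to finite rank. For fixed $k$ and large $n$, we prove that the normal closure of $\Aut(F_{n-k})$ in $\IA_n\cdot\Aut(F_{n-k})$ has property (T) and contains $[\IA_n,\IA_n]$. We then show that an extra cohomology class on a finite index subgroup would give a class that is virtually invariant under $\Aut(F_{n-k})$, with $k$ independent of the subgroup, and deduce the main theorem. Section~\ref{sec:comments} contains examples and comments. The computations with automorphisms are collected in Appendix~\ref{sec:identities}.

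Several ingredients have precedents. Limits of actions based at points of almost minimal energy are used in \cite{Sha00}. The role of commuting generators with disjoint supports in large rank goes back to \cite{KKN21,Nit20,Oza24}. The weak limits of Section~\ref{sec:weak} are an affine version of the double coset semigroups of Olshanski, which are studied for $\Aut(F_\infty)$ in \cite{Ner16}. The ambient arithmetic group is used to study the homology of subgroups of $\IA_n$ in \cite{PaSu12,ErHe18}.

\subsection{Notations and conventions}
Automorphisms are composed from right to left, and $[u,v]=uvu^{-1}v^{-1}$. We write $F(Z)$ for the free group on a set $Z$ of letters. An automorphism is \emph{supported} in $Z$ if it preserves $F(Z)$ and fixes all other letters. A letter is \emph{fresh} if it lies outside the supports and the words under discussion.

If $F$ is the ambient free group and $a$ is a letter, then $F_a$ is the subgroup generated by the other letters. For $u,v\in F_a$, let $(u,v)_a$ be the automorphism that sends $a$ to $u^{-1}av$ and fixes the other letters. The map $(u,v)\mapsto(u,v)_a$ is a homomorphism on $F_a\times F_a$. Put
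$$R_a(v)=(1,v)_a,\qquad C_a(v)=(v,v)_a .$$
If an automorphism $\phi$ fixes $a$ and preserves $F_a$, then
\begin{equation}\label{conj}
\phi\,(u,v)_a\,\phi^{-1}=(\phi(u),\phi(v))_a,\qquad R_a(v)^{-1}\phi\, R_a(v)=R_a\big(v^{-1}\phi(v)\big)\,\phi .
\end{equation}
An \emph{action} always means an action by affine isometries on a real Hilbert space.

\section{Summary of known results}\label{sec:known}

\subsection{Generators}
By Nielsen's theorem, $\Aut(F_n)$ is generated by the $R_a(b)$ and the inversions of single letters. The \emph{Nielsen transvections} $(1,b^{\pm1})_a$ and $(b^{\pm1},1)_a$ generate the preimage $\SAut(F_n)$ of $\SL_n(\Z)$. By \cite{Mag35}, $\IA_n$ is generated by the \emph{Magnus generators}
$$C_a(b),\qquad R_a([b,c]),\qquad a,b,c\text{ distinct letters}.$$

\subsection{Property (T)}
A countable group has property (T) if and only if each of its actions has a fixed point. A non-empty bounded subset of a Hilbert space has a unique circumcenter, which lies in its closed convex hull. We refer to \cite{BHV08} for these facts. We also need the lower bound for Kazhdan constants from \cite{KKN21}.

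\begin{theorem}[Kaluba, Kielak and Nowak]\label{th:KKN}
For $m\geq6$ the group $\Aut(F_m)$ has property \textup{(T)}. There is a constant $c>0$ such that, for $m\geq 6$, the Kazhdan constant of $\SAut(F_m)$ with respect to the Nielsen transvections is at least $c\,m^{-1/2}$.
\end{theorem}

Thus, in any orthogonal representation, the distance from a vector $\eta$ to the $\SAut(F_m)$-invariant vectors is at most $c^{-1}m^{1/2}\max_\nu\|\nu\eta-\eta\|$, where $\nu$ runs over the Nielsen transvections.

\subsection{Superrigidity}
The following result is contained in \cite[\S16]{BMS67} and \cite{Mar91}.

\begin{theorem}\label{th:rigid}
Let $n\geq3$. Every finite-dimensional complex representation of a finite index subgroup of $\SL_n(\Z)$ agrees, on a further subgroup of finite index, with a rational representation of $\SL_n(\C)$.
\end{theorem}

\section{Fixed points in infinite rank}\label{sec:stable}

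\subsection{The stable groups}
Fix a finite set $O$ of \emph{marked} letters and an infinite set $X=\{x_1,x_2,\dots\}$ of \emph{unmarked} letters. Put $F=F(O\cup X)$ and $X_m=\{x_1,\dots,x_m\}$. All automorphisms of $F$ are assumed to have finite support. Define
$$A_m=\Aut(F(X_m)),\qquad G_m=\IA(F(O\cup X_m))\cdot A_m,$$
and let $A$, $\calI$ and $G=\calI A$ be the unions over $m$ of $A_m$, $\IA(F(O\cup X_m))$ and $G_m$, respectively. A \emph{copy} of an automorphism is a conjugate of it by a permutation of $X$.

For distinct $o,p\in O$ and $w\in F(X)$, put $T_{o,p}(w)=(w,pwp^{-1})_o$. Consider the following finite subsets of $G$, where $o\neq p$ run over $O$:
\begin{align*}
S_1&=\big\{R_{x_1}(ox_2o^{-1}),\ R_{x_1}(o^{-1}x_2o),\ R_{x_1}([o,p])\big\},\\
S_2&=S_1\cup\big\{C_o(x_1),\ R_o([x_1,x_2])\big\},\\
S&=S_2\cup\big\{T_{o,p}(x_1)\big\}.
\end{align*}
They generate groups
$$B_1=\langle A,S_1\rangle,\qquad B_2=\langle A,S_2\rangle,\qquad D=\langle A,S\rangle,\qquad D_m=\langle A_m,S\rangle .$$

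Let $\Phi$ be the kernel of the map $F\to\Z^O$ that records the exponent sums of the marked letters. It is the normal closure of $X$ and the commutators $[o,p]$. It contains $[F,F]$ and is preserved by $G$. For a letter $a$, put $\Phi_a=\Phi\cap F_a$ and
\begin{align*}
\Lambda^0_a&=\big\{(u,v)_a: u,v\in\Phi_a,\ u^{-1}v\in[\Phi_a,\Phi_a]\big\},\\
\Lambda_a&=\big\{(u,v)_a: u,v\in\Phi_a,\ u^{-1}v\in[\Phi_a,F_a]\big\}.
\end{align*}
The next three statements are proved in Appendix~\ref{sec:identities}.

\begin{lemma}\label{lemma:contain}
\begin{enumerate}[\rm(a)]
\item $B_1$ contains $(u,v)_x$ for all $x\in X$ and $u,v\in\Phi_x$.
\item $B_2$ contains $\Lambda_a^0$ for every letter $a$.
\item $D$ contains $\Lambda_a$ for every letter $a$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lemma:far}
Let $g\in G$, and let $t$ be a copy of an element of $S$ whose unmarked letters lie outside a support of $g$.
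\begin{enumerate}[\rm(a)]
\item If $t$ is a copy of an element of $S_1$, then $gtg^{-1}\in B_1$.
\item If $g$ or $g^{-1}$ is a Magnus generator, then $gtg^{-1}\in D$.
\item If $g=T_{o,p}(x)^{\pm1}$ with $x\in X$, then $gtg^{-1}\in\langle B_2,t\rangle$.
\end{enumerate}
\end{lemma}

\begin{proposition}\label{prop:normal}
For all sufficiently large $m$, the group $D_m$ is the normal closure of $A_m$ in $G_m$, and $G_m/D_m$ is abelian.
\end{proposition}

\subsection{Weak limits}\label{sec:weak}
Consider an action of $D$ on $\calH$ for which $Y=\Fix(A)$ is non-empty. For a finite set $J\subset X$, let $A^J$ consist of the elements of $A$ supported in $X\setminus J$. Put $Y_J=\Fix(A^J)$, let $\pi_J$ be the nearest point projection onto $Y_J$, and write $\pi=\pi_\emptyset$. We have $\pi_J\beta=\pi_J$ for $\beta\in A^J$. An element of $D$ supported in $O\cup J$ commutes with $A^J$, and so preserves $Y_J$. Note also that continuous affine maps are weakly continuous.

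\begin{lemma}\label{lemma:weak}
Let $J\subseteq K$ be finite subsets of $X$. Let $\theta_j\in A^J$ be permutations such that $\theta_j(K\setminus J)$ eventually avoids every finite set. Then $\theta_jz$ converges weakly to $\pi_Jz$ for all $z\in Y_K$.
\end{lemma}

\begin{proof}
The sequence is bounded, since its distance to a point of $Y$ is constant. Each element of $A^J$ fixes $\theta_jz$ for large $j$, so every weak limit point lies in $Y_J$. Since $\pi_J\theta_jz=\pi_Jz$, that limit point is $\pi_Jz$.
\end{proof}

\begin{lemma}\label{lemma:idem}
Let $J\subseteq K$, and let $s\in D$ be supported in $O\cup K$. Assume that $s\cdot\theta s\theta^{-1}$ is conjugate to $s$ under $A^J$ for each permutation $\theta\in A^J$ such that $\theta(K\setminus J)$ is disjoint from $K$. Then $Y_J\cap\Fix(s)$ is non-empty, and $\pi_Js|_{Y_J}$ is the nearest point projection onto this set.
\end{lemma}

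\begin{proof}
Put $\alpha=\pi_Js|_{Y_J}$ and $s_j=\theta_js\theta_j^{-1}$, with $\theta_j$ as in Lemma~\ref{lemma:weak}. For $z\in Y_J$, the points $s_jz=\theta_jsz$ converge weakly to $\alpha z$. By assumption, $\pi_Jss_jz=\alpha z$ for large $j$. Hence $\alpha^2=\alpha$.

Now let $z$ lie in the image of $\alpha$, and put $d=\|sz-z\|$. The vectors $s_jz-z$ have norm $d$ and converge weakly to zero. Using the assumption again, for large $j$,
$$d^2=\|ss_jz-z\|^2=\|(s_jz-z)-(s^{-1}z-z)\|^2\longrightarrow 2d^2 .$$
So $d=0$, and the image of $\alpha$ is $Y_J\cap\Fix(s)$. An idempotent affine contraction is the nearest point projection onto its image.
\end{proof}

\begin{lemma}\label{lemma:preserve}
Let $S'\subseteq S$, $B=\langle A,S'\rangle$ and $g\in D$. Assume that $g^{-1}tg\in B$ for every copy $t$ of an element of $S'$ whose unmarked letters lie outside a support of $g$. Then $\pi g$ maps $\Fix(B)$ into itself.
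\end{lemma}

\begin{proof}
Choose a finite $K\supseteq X_2$ such that $g$ is supported in $O\cup K$. Let $\theta_j$ be involutions that exchange $K$ with disjoint sets tending to infinity. If $z\in\Fix(B)$ and $s\in S'$, then $\theta_js\theta_j$ fixes $gz$. So $s$ fixes $\theta_jgz$, and hence also its weak limit $\pi gz$.
\end{proof}

\subsection{Functions bounded on commutators}
The next lemma is a variant of the fact that two random elements of a non-abelian finite group commute with probability at most $5/8$, see \cite{Gus73}.

\begin{lemma}\label{lemma:comm}
Let $H$ be a countable group. Let $\psi$ be a conditionally negative definite function on $[H,H]$, with $\psi(1)=0$, that is invariant under conjugation by $H$. If $\psi([u,v])\leq M$ for all $u,v\in H$, then $\psi\leq\frac83M$.
\end{lemma}

\begin{proof}
For $t>0$, let $\tau$ equal $e^{-t\psi}$ on $[H,H]$ and zero elsewhere. This is a positive definite class function on $H$, so it defines a tracial von Neumann algebra. Write its central decomposition as $\tau=\int\tau_\omega\,d\nu(\omega)$, and let $E$ be the center-valued trace. For $u\in H$, the vector $E(u)$ lies in the $L^2$-closed convex hull of the conjugates of $u$. Therefore
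$$\int|\tau_\omega(u)|^2\,d\nu(\omega)=\langle E(u),u\rangle\geq\inf_{h\in H}\tau(u^{-1}huh^{-1})\geq e^{-tM}.$$
Integrate in $u$ against $\mu^{*2j}$, where $\mu$ is a symmetric probability measure with support $H$, and let $j\to\infty$. By the mean ergodic theorem, the average of $|\tau_\omega|^2$ tends to $d^{-2}$ if $\tau_\omega$ is the normalized character of an irreducible representation of finite dimension $d$. Otherwise the factor has type $\mathrm{II}_1$, its representation has no finite-dimensional subrepresentation, and the limit is zero.

Let $q$ be the measure of the set of $\omega$ for which $\tau_\omega$ is not one-dimensional. We get $e^{-tM}\leq 1-\frac34q$, so $q\leq\frac43tM$. One-dimensional characters are trivial on $[H,H]$. Hence $e^{-t\psi}\geq1-2q\geq1-\frac83tM$. Let $t\to0$.
\end{proof}

\subsection{The fixed point theorem}

\begin{theorem}\label{th:stable}
Every action of $D$ with an $A$-fixed point has a $D$-fixed point.
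\end{theorem}

\begin{proof}
We find fixed points for $B_1$, $B_2$ and $D$ in turn.

\smallskip
\emph{Step 1: the group $B_1$.} Let $v\in\Phi$, let $J$ contain the unmarked letters of $v$, and let $x,y\in X\setminus J$ be distinct. The product $R_x(v)R_y(v)$ fixes $yx^{-1}$, so it is the conjugate of $R_x(v)$ by $R_y(x^{-1})\in A^J$. By Lemmas~\ref{lemma:contain}(a) and~\ref{lemma:idem}, the map $\Pi_v=\pi_JR_x(v)$ is the projection of $Y_J$ onto the points of $Y_J$ fixed by $R_x(v)$. By Lemma~\ref{lemma:weak}, $\Pi_vz$ is the weak limit of $R_{x_j}(v)z$ as $j\to\infty$. Thus $\Pi_v$ does not depend on $J$ or $x$, and it extends to a projection of the closure $Y_\infty$ of $\bigcup_JY_J$.

These projections have three properties.
\begin{enumerate}[\rm(i)]
\item They commute. Indeed, $\Pi_v\Pi_{v'}=\pi_JR_x(v)R_y(v')$ on $Y_J$ when $J$ is large, and $R_x(v)$ commutes with $R_y(v')$.
\item For $z\in Y_\infty$, the set $\{v:\Pi_vz=z\}$ is a subgroup of $\Phi$. Indeed, the identity $\Pi_{v^{-1}v'}\Pi_v\Pi_{v'}=\Pi_v\Pi_{v'}$ holds on $Y_J$ for large $J$, and hence on $Y_\infty$.
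\item $\beta\Pi_v\beta^{-1}=\Pi_{\beta(v)}$ for $\beta\in A$.
\end{enumerate}

Fix $\xi\in Y$ and put $d=\max_{s\in S_1}\|s\xi-\xi\|$. For $\ve\in O\cup O^{-1}$ and $w\in F(X)$, write $\Pi(w)=\Pi_{\ve w\ve^{-1}}$. We claim that, for every $r$,
\begin{equation}\label{subproduct}
\|\xi-\Pi(x_1)\cdots\Pi(x_r)\xi\|^2\leq2d^2 .
\end{equation}
We use random subproducts, as in \cite{BCFLS95}. For $E\subseteq\{1,\dots,r\}$, let $w_E$ be the product of the $x_j$, $j\in E$, in increasing order. If $E\neq\emptyset$, then $R_x(\ve w_E\ve^{-1})$ is $A$-conjugate to an element of $S_1$. So $\|\xi-\Pi(w_E)\xi\|\leq d$ for all $E$.

Take the origin at a common fixed point of $\Pi(x_1),\dots,\Pi(x_r)$, which exists by (i). By (ii), the $\Pi(w_E)$ become commuting linear projections. Consider a joint eigenspace on which some $\Pi(x_j)$ vanishes, and take the largest such $j$. If $j\notin E$, then $\Pi(w_E)$ and $\Pi(w_{E\cup\{j\}})$ cannot both be the identity there, because $x_j$ lies in the subgroup generated by $w_E$, $w_{E\cup\{j\}}$ and $x_{j+1},\dots,x_r$. So at least half of the $\Pi(w_E)$ vanish on this eigenspace. Hence
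$$1-\Pi(x_1)\cdots\Pi(x_r)\leq 2\cdot2^{-r}\sum_E\big(1-\Pi(w_E)\big),$$
which gives \eqref{subproduct}.

Let $Z_r$ be the common fixed set of the $\Pi_{[o,p]}$ and of the $\Pi_{\ve x_j\ve^{-1}}$, for all $\ve$ and all $j\leq r$. By (i) and \eqref{subproduct}, the decreasing closed affine subspaces $Z_r$ all meet one ball centered at $\xi$. Their intersection $Z$ is therefore non-empty. It is $A$-invariant by (ii) and (iii). The point of $Z$ nearest to $\xi$ lies in $Y$, and so it is fixed by $A$ and by $S_1$.

\smallskip
\emph{Step 2: the group $B_2$.} Let $z\in\Fix(B_1)$. Let $\Lambda$ be the group of all products
$$\prod_{o\in O}C_o(u_o)R_o(w_o),\qquad u_o\in F(X),\quad w_o\in[F(X),F(X)] .$$
It is normalized by $A$, and $B_2=\langle B_1,\Lambda\rangle$ by Lemma~\ref{lemma:contain}(b). We show that $\Lambda z$ is bounded.

If $x$ is fresh, then $C_o(u)=C_o(x^{-1})C_o(xu)$ is a product of two $A$-conjugates of $C_o(x_1)$. So these elements move $z$ by a bounded amount. Next, $\psi(w)=\|R_o(w)z-z\|^2$ is a conditionally negative definite function on $[F(X),F(X)]$. It is $A$-invariant, and in particular invariant under conjugation by $F(X)$. Given $u,v\in F(X)$, write $u=x^{-1}\cdot xu$ and $v=y^{-1}\cdot yv$ with fresh $x\neq y$. Expanding the commutator expresses $[u,v]$ as a product of four conjugates of elements in the $A$-orbit of $[x_1,x_2]$. Hence $\psi([u,v])\leq16\,\psi([x_1,x_2])$, and $\psi$ is bounded by Lemma~\ref{lemma:comm}.

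The circumcenter $z'$ of $\Lambda z$ is fixed by $\Lambda$ and by $A$. Since $z'=\pi z'$, it lies in the closed convex hull of $\pi\Lambda z$. This hull is contained in $\Fix(B_1)$ by Lemmas~\ref{lemma:far}(a) and~\ref{lemma:preserve}. So $z'$ is fixed by $B_2$.

\smallskip
\emph{Step 3: the group $D$.} We add the remaining elements of $S$ one at a time. Suppose that $S_2\subseteq S'\subseteq S$ and that $B=\langle A,S'\rangle$ has a fixed point $z$. Let $s=T_{o,p}(x_1)$. By Lemmas~\ref{lemma:far}(c) and~\ref{lemma:preserve}, $\pi sz$ is fixed by $B$. For $j\neq1$, the product $s\,T_{o,p}(x_j)=T_{o,p}(x_1x_j)$ is the conjugate of $s$ by $R_{x_1}(x_j)$. So $\pi sz$ is also fixed by $s$, by Lemma~\ref{lemma:idem} with $J=\emptyset$.
\end{proof}

\section{Property (T) and the first homology}\label{sec:finite}

\subsection{Passing to finite rank}

\begin{theorem}\label{th:T}
For every finite set $O$ there is an $m_0$ such that, for $m\geq m_0$, the normal closure of $A_m$ in $G_m$ has property \textup{(T)} and contains $[G_m,G_m]$.
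\end{theorem}

\begin{proof}
By Proposition~\ref{prop:normal}, it remains to prove that $D_m$ has property (T) for large $m$. Suppose that, for infinitely many $m\geq6$, it acts on a Hilbert space $\calH_m$ without a fixed point. The set $\Fix(A_m)$ is non-empty by Theorem~\ref{th:KKN}. On this set, consider
$$e(z)=\sum_{s\in S}\|sz-z\|^2>0,\qquad \eta(z)=\sum_{s\in S}(2z-sz-s^{-1}z).$$
The gradient of $e$ along $\Fix(A_m)$ is $2P_m\eta(z)$, where $P_m$ is the projection onto the vectors invariant under the linear action of $A_m$. Apply Ekeland's variational principle to $\sqrt e$ and then rescale the metric. We obtain $z_m\in\Fix(A_m)$ such that $\eta_m=\eta(z_m)$ satisfies
$$e(z_m)=1,\qquad \|P_m\eta_m\|\leq 1/m,\qquad\|\eta_m\|\leq2\sqrt{|S|}.$$

The vector $\eta_m$ is invariant under $\Aut(F(X_m\setminus X_2))$. Let $\bar\eta_m$ be the average of $\theta\eta_m$ over all permutations $\theta$ of $X_m$. A given Nielsen transvection fixes $\theta\eta_m$ unless one of its two letters lies in $\theta(X_2)$, which happens for at most a fraction $4/m$ of the permutations. So it moves $\bar\eta_m$ by $O(1/m)$.

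The projection of $\eta_m$ onto the $\SAut(F(X_m))$-invariant vectors is also fixed by the inversion of $x_3$, so it equals $P_m\eta_m$. The vector $\bar\eta_m$ has the same projection. Theorem~\ref{th:KKN} now gives $\|\bar\eta_m\|=O(m^{-1/2})$. The inner product $\langle\eta_m,\theta\eta_m\rangle$ takes the same value $c_m$ for all $\theta$ with $\theta(X_2)\cap X_2=\emptyset$, and $\|\bar\eta_m\|^2=c_m+O(1/m)$. Therefore $c_m\to0$.

Let $(\calH,z)$ be an ultralimit of the pointed spaces $(\calH_m,z_m)$. Each element of $D$ moves $z_m$ by an amount bounded in $m$, so $D$ acts on $\calH$. The point $z$ is fixed by $A$ and has $e(z)=1$. Moreover, $\eta=\eta(z)$ is orthogonal to $\theta\eta$ whenever $\theta(X_2)\cap X_2=\emptyset$. Let $P$ be the projection onto the $A$-invariant vectors. Lemma~\ref{lemma:weak}, applied to $z+\eta$, shows that $P\eta$ is a weak limit of such vectors $\theta\eta$. So $P\eta=0$.

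Thus $z$ is a critical point of the convex function $e$ on $\Fix(A)$, and the minimum of $e$ on this set is $1$. This contradicts Theorem~\ref{th:stable}.
\end{proof}

\subsection{A uniform bound for highest weights}
If $N$ has finite index in $\IA_n$ and is normal in $\Aut(F_n)$, then $\Aut(F_n)$ acts by conjugation on the finite-dimensional space $H^1(N;\C)=\Hom(N,\C)$. The subgroup $\IA_n$ acts through the finite group $\IA_n/N$.

\begin{proposition}\label{prop:weights}
There is an absolute constant $k$ with the following property. Let $n\geq2k+3$, let $N$ be as above, and let $V\neq0$ be an $\Aut(F_n)$-invariant subspace of $H^1(N;\C)$. Then some non-zero vector of $V$ has finite orbit under $\IA_n\cdot\Aut(F_{n-2k})$, where $F_{n-2k}$ is generated by the letters numbered $k+1,\dots,n-k$.
\end{proposition}

\begin{proof}
By Selberg's lemma, a finite index subgroup $\Gamma$ of $\SAut(F_n)$ has torsion-free image in $\GL(V)$. Then $\Gamma\cap\IA_n$ acts trivially, so $\Gamma$ acts through its image in $\SL_n(\Z)$. By Theorem~\ref{th:rigid}, after shrinking $\Gamma$ we may assume that it acts through a rational representation $\rho$ of $\SL_n(\C)$. Let $\lambda_1\geq\dots\geq\lambda_n$ be a highest weight of $\rho$.

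Fix $h\in\Aut(F_2)$ whose matrix has eigenvalues $b>1$ and $b^{-1}$. Put $r=\lfloor n/2\rfloor$, and let $g$ be the product of $r$ copies of $h$ acting on disjoint pairs of letters. A Magnus generator $s$ commutes with all but at most three of these copies. Up to relabeling there are finitely many configurations, each involving at most six letters. Hence $g^{-1}sg$ is a word of length at most $L$ in the Magnus generators, where $L$ is an absolute constant. In the word metric of $\IA_n$ this gives $|g^{-j}\phi g^j|\leq L^j|\phi|$ for $\phi\in\IA_n$ and $j\geq0$.

Every homomorphism $N\to\C$ is Lipschitz for this metric, since $N$ has finite index. So $g$ has spectral radius at most $L$ on $V$. A power of $g$ lies in $\Gamma$, and the matrix of $g$ is diagonalizable with the eigenvalues $b$ and $b^{-1}$ each occurring $r$ times. It follows that
$$\sum_{i=1}^r(\lambda_i-\lambda_{n+1-i})\leq k:=\Big\lceil\frac{\log L}{\log b}\Big\rceil .$$
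The summands are non-negative integers and do not increase with $i$. Therefore $\lambda_{k+1}=\dots=\lambda_{n-k}$, and a highest weight vector of weight $\lambda$ is fixed by the middle block $\SL_{n-2k}(\C)$. This vector is fixed by the intersection of $\Gamma$ with $\IA_n\cdot\Aut(F_{n-2k})$, which has finite index in the latter group.
\end{proof}

\subsection{Finite index subgroups}

\begin{theorem}\label{th:main}
There is an $n_0$ such that, for every $n\geq n_0$ and every finite index subgroup $N$ of $\IA_n$, the inclusion induces an isomorphism
$$H_1(N;\Q)\cong H_1(\IA_n;\Q).$$
\end{theorem}

\begin{proof}
Take $k$ from Proposition~\ref{prop:weights}, and $m_0\geq3$ from Theorem~\ref{th:T} for $|O|=2k$. Put $n_0=m_0+2k$. For $n\geq n_0$ and $m=n-2k$, we identify $\IA_n\cdot\Aut(F_{n-2k})$ with $G_m$.

Restriction to a finite index subgroup is injective on $H^1(\,\cdot\,;\C)$. Since $\IA_n$ is finitely generated, we may therefore shrink $N$ and assume that it is normal in $\Aut(F_n)$. Put $K=\IA_n/N$. Then $H^1(\IA_n;\C)=H^1(N;\C)^K$. Let $V$ be the sum of the non-trivial $K$-isotypic components of $H^1(N;\C)$. It is $\Aut(F_n)$-invariant, and we must show that $V=0$.

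Suppose not. By Proposition~\ref{prop:weights}, the subspace $U\subseteq V$ of vectors with finite $G_m$-orbit is non-zero. The group $G_m$ acts on the dual space $U^*$ through a finite quotient, so it preserves an inner product. Evaluation gives a non-zero $G_m$-equivariant homomorphism $\tau:N\to U^*$.

Consider the exact sequence
$$H^1(G_m;U^*)\to\Hom(N,U^*)^{G_m}\to H^2(G_m/N;U^*).$$
The last term vanishes, because $K$ is a finite normal subgroup of $G_m/N$ and $(U^*)^K=0$. Hence $\tau$ extends to a cocycle on $G_m$. This cocycle defines an action of $G_m$ on $U^*$ in which each $\phi\in N$ is the translation by $\tau(\phi)$.

By Theorem~\ref{th:T}, the fixed set of $[\IA_n,\IA_n]$ is non-empty. On this finite-dimensional affine space, $\IA_n$ acts through an abelian group, and the linear part has no non-zero invariant vector. Such an action has a fixed point. This point is fixed by $N$, so $\tau=0$, which is a contradiction.
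\end{proof}

\begin{corollary}
Let $n\geq n_0$.
\begin{enumerate}[\rm(a)]
\item No finite index subgroup of $\IA_n$ maps onto a non-abelian free group.
\item Every virtually nilpotent quotient of $\IA_n$ is finite-by-nilpotent.
\item The conclusion of Theorem~\textup{\ref{th:main}} also holds for the image of $\IA_n$ in $\operatorname{Out}(F_n)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Otherwise the first Betti numbers of finite index subgroups would be unbounded.

(b) Let $Q$ be such a quotient, and let $Q_0$ be a torsion-free nilpotent normal subgroup of finite index. By Theorem~\ref{th:main}, $Q$ acts trivially on $H_1(Q_0;\Q)$. It then acts trivially on all factors of the rational lower central series of $Q_0$. So $Q_0$ lies in a term of the upper central series of $Q$. By Baer's theorem, a term of the lower central series of $Q$ is finite.

(c) It suffices to treat normal subgroups of finite index. The space $H^1(\,\cdot\,;\C)$ of such a subgroup embeds equivariantly in that of its preimage in $\IA_n$, on which $\IA_n$ acts trivially.
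\end{proof}

\section{Examples and comments}\label{sec:comments}

\subsection{Small ranks}
\begin{example}\label{ex:small}
The group $\IA_2$ is free of rank two. By \cite{GrLu09}, a finite index subgroup $\Gamma$ of $\Aut(F_3)$ maps onto a non-abelian free group. The image of $\Gamma\cap\IA_3$ is finitely generated and normal. It is non-trivial, since finite index subgroups of $\GL_3(\Z)$ have finite abelianization. Hence it has finite index, and Theorem~\ref{th:main} fails for $n=2,3$.
\end{example}

The ultralimit in Theorem~\ref{th:T} is the step that makes $n_0$ inexplicit. We do not know whether one can take $n_0=4$.

\subsection{Infinite-dimensional coefficients}
A group has Shalom's property $H_T$ if its first reduced cohomology vanishes for every unitary representation without non-zero invariant vectors \cite{Sha04}. Theorem~\ref{th:T} gives this property for $\IA_n\cdot\Aut(F_{n-k})$ when $k$ is fixed and $n$ is large. Indeed, every cocycle is cohomologous to one that factors through the abelian group $G_m/D_m$, and abelian groups have $H_T$.

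For $\IA_n$ itself, Theorem~\ref{th:main} is the case of $H_T$ in which the representation has finite image. We have not proved the general case, since Proposition~\ref{prop:weights} depends on finite dimensionality. See \cite{Oza24} for property $H_T$ of elementary matrix groups over rings without unit.

\appendix
\section{Identities between automorphisms}\label{sec:identities}
We use \eqref{conj} throughout.

\subsection{Proof of Lemma~\ref{lemma:contain}}
(a) Let $W$ be the set of $v\in F$ such that $R_x(v)\in B_1$ for one, and hence every, $x\in X$ not occurring in $v$. It is a subgroup containing $X$ and the $[o,p]$. Let $v\in W$, let $\ve\in O\cup O^{-1}$, and let $x,y$ be fresh. Conjugating $R_x(\ve y\ve^{-1})$ by $R_y(v)$ shows that $\ve yv\ve^{-1}\in W$, and so $\ve v\ve^{-1}\in W$. Thus $W$ is normal in $F$ and contains $\Phi$. Conjugation by the inversion of $x$ turns $(1,v)_x$ into $(v,1)_x$.

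(b) For a letter $a$, let $H_a$ be the group generated by
\begin{equation}\label{Ha}
C_a(x),\qquad R_a([x,y]),\qquad R_x(v),
\end{equation}
where $x,y\in X\setminus\{a\}$ are distinct and $v\in\Phi_a\cap\Phi_x$. By (a), $H_a\subseteq B_2$. We prove the more precise statement
\begin{equation}\label{deep}
\Lambda_a^0\subseteq H_a .
\end{equation}
Let $v,v'\in\Phi_a$, and let $x,y$ be fresh. Conjugating $C_a(x)$ by $R_x(v)$ gives $C_a(xv)$, so $C_a(v)\in H_a$. It follows that $W_a=\{w\in\Phi_a:R_a(w)\in H_a\}$ is a normal subgroup of $\Phi_a$. Conjugating $R_a([x,y])$ shows that, modulo $W_a$, each of $x$ and $xv$ commutes with each of $y$ and $yv'$. Hence $[v,v']\in W_a$. Since $(u,v)_a=C_a(u)R_a(u^{-1}v)$, we obtain \eqref{deep}.

(c) By (a), we may assume that $a\in O$. The group $\{w\in\Phi_a:R_a(w)\in D\}$ contains $[\Phi_a,\Phi_a]$. For $p\in O\setminus\{a\}$ and $x\in X$ it also contains $x^{-1}pxp^{-1}$, because
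\begin{equation}\label{Tsplit}
T_{a,p}(x)=C_a(x)\,R_a(x^{-1}pxp^{-1}).
\end{equation}
Conjugate by $R_x(v)$, with $v\in\Phi_a$ and $x$ fresh, and compute modulo $[\Phi_a,\Phi_a]$. We find that the group contains $v^{-1}pvp^{-1}$. These elements generate $[\Phi_a,F_a]$ modulo $[\Phi_a,\Phi_a]$. \qed

\subsection{Proof of Lemma~\ref{lemma:far}}
If $t=R_x(v)$ is a copy of an element of $S_1$, then $gtg^{-1}=R_x(g(v))\in B_1$. This proves (a), and also (b) and (c) for such $t$.

For the other $t$, we treat (b) and (c) together. In both cases $g=(u,v)_a$ for some letter $a$, with $u^{-1}v\in[F_a,F_a]$. Put $E=\Lambda_a$ in case (b) and $E=\Lambda_a^0$ in case (c). By Lemma~\ref{lemma:contain}, it suffices to show that
$$gtg^{-1}\in\langle B_2,E,t\rangle .$$

We begin with a general observation. Let $\phi$ fix $a$, preserve $F_a$ and act trivially on $F_a/\Phi_a$. In case (c), assume also that $\phi$ fixes the unmarked letter of $g$. Then
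\begin{equation}\label{error}
g\phi g^{-1}\phi^{-1}=\big(u\phi(u)^{-1},\,v\phi(v)^{-1}\big)_a\in E .
\end{equation}
In case (b) this holds because $w\mapsto w\phi(w)^{-1}$ induces a homomorphism from $F_a$ to the abelian group $\Phi_a/[\Phi_a,F_a]$, which takes the same value on $u$ and $v$. In case (c) we have $u=x^{\pm1}$ and $v=px^{\pm1}p^{-1}$. Writing $\phi(p)=pf$ with $f\in\Phi_a$, the two components are $1$ and $p[x^{\pm1},f]p^{-1}\in[\Phi_a,\Phi_a]$.

Now write $t=(u',v')_q$, where $q\in O$ and $u',v'\in\Phi_q$. There are three cases.

\emph{Case 1: $q=a$.} Here $[g,t]=([u,u'],[v,v'])_a$. Both components lie in $[\Phi_a,F_a]$, and in case (c) they lie in $[\Phi_a,\Phi_a]$. So $[g,t]\in E$.

\emph{Case 2: $q\neq a$, and $a$ does not occur in $u'$ or $v'$.} Apply \eqref{error} with $\phi=t$.

\emph{Case 3: $t=T_{q,a}(x')$ with $a\in O$ and $x'\in X$.} By \eqref{Tsplit} and Case~2, it suffices to treat $t'=R_q(w_0)$, where $w_0=x'^{-1}ax'a^{-1}$. Let $y$ be a fresh unmarked letter and put $R=R_q(y)$. By \eqref{conj},
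\begin{equation}\label{steinberg}
R^{-1}R_y(w_0)R=t'R_y(w_0).
\end{equation}
By \eqref{error}, $gRg^{-1}=\delta R$ with $\delta\in E$. Since $g(a)\in a\Phi$ and $g$ fixes $x'$, we have $g(w_0)=w_0w_1$ with $w_1\in[\Phi_y,\Phi_y]$. Conjugating \eqref{steinberg} by $g$ gives
$$gt'g^{-1}=(R^{-1}\delta^{-1}R)\,\big(R^{-1}R_y(w_0)R\big)\,\big(R^{-1}R_y(w_1)R\big)\,(R^{-1}\delta R)\,R_y(w_0w_1)^{-1}.$$
The first and fourth factors lie in $E$, since $R$ fixes $a$ and preserves $F_a$ and $\Phi_a$. The second lies in $\langle B_1,t'\rangle$ by \eqref{steinberg}, and the last lies in $B_1$.

For the third factor, $R_y(w_1)\in H_y$ by \eqref{deep}. So it suffices to check that $R^{-1}H_yR\subseteq B_2$, which we do on the generators \eqref{Ha}. If $x\in X\setminus\{y\}$, then $R^{-1}R_x(f)R=R_x(R^{-1}(f))$ lies in $B_1$ for $f\in\Phi_x$. Each remaining generator $\phi$ belongs to $A\cap\calI$, and
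$$R^{-1}\phi R=R_q\big(y^{-1}\phi(y)\big)\,\phi,\qquad y^{-1}\phi(y)\in[F(X),F(X)] .$$
This element lies in $B_2$ by Lemma~\ref{lemma:contain}(b). \qed

\subsection{Proof of Proposition~\ref{prop:normal}}
We first prove the corresponding statements for $D\subseteq G$.

\emph{The group $D$ is normal.} By Lemma~\ref{lemma:contain}, every Magnus generator that involves an unmarked letter lies in $D$, except possibly the $C_x(o)$ with $x\in X$ and $o\in O$. So $G$ is generated by $D$, the $C_{x_3}(o)$, and the Magnus generators supported in $O$. By Lemma~\ref{lemma:far}(b), these additional generators and their inverses conjugate $S$ into $D$. Those supported in $O$ commute with $A$. The element $C_{x_3}(o)^{\pm1}$ commutes with the inversions in $A$, and it conjugates each $R_x(y)\in A$ to an element $R_x(v)$ with $v\in\Phi_x$. So it conjugates $A$ into $B_1$.

\emph{The group $D$ is the normal closure $D'$ of $A$.} We check that $S\subseteq D'$. Conjugating $R_{x_1}(x_2)$ by $C_{x_2}(o^{\pm1})$ and by $R_{x_2}([o,p])$ gives $S_1\subseteq D'$. If $s(w)$ denotes $C_o(w)$ or $T_{o,p}(w)$, then $s(x_2)s(x_1)$ is $A$-conjugate to $s(x_2)$, so $s(x_1)\in D'$. Finally, $R_o([x_3x_1,x_2])$ is $A$-conjugate to $R_o([x_3,x_2])$, and
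$$[x_3x_1,x_2]=x_3[x_1,x_2]x_3^{-1}\,[x_3,x_2] .$$
So $D'$ contains $R_o(x_3[x_1,x_2]x_3^{-1})$, and hence $R_o([x_1,x_2])$.

In particular, $\Aut(F(O))$ normalizes $D$, because it normalizes $G$ and commutes with $A$. It therefore acts on $Q=G/D$.

\emph{The group $Q$ is abelian.} Consider Magnus generators $s=(u,v)_a$ and $t=(u',v')_b$. If $a=b$, then $[s,t]=([u,u'],[v,v'])_a$. The components lie in $[F_a,F_a]$ and are congruent modulo $\gamma_3F_a$, so $[s,t]\in\Lambda_a$. If $a\neq b$ and $a$ does not occur in $u'$ or $v'$, then $[s,t]\in\Lambda_a$ by \eqref{error}. The same applies with $s$ and $t$ exchanged. The class of $C_x(o)$ in $Q$ does not depend on $x\in X$, so taking $x$ fresh shows that it is central. We are left with generators supported in $O$, each of which involves the letter moved by the other.

Take first $s=C_a(b)$ and $t=C_b(a)$. For a finite set $Z$ of letters and $w\in F(Z)$, let $\iota_Z(w)$ be the automorphism $c\mapsto w^{-1}cw$ of $F(Z)$, extended by the identity. With $Z=\{a,b\}$ we have $[s,t]=\iota_Z(w)$ for some $w\in[F(Z),F(Z)]$. Let $x\in X$ and $Z'=Z\cup\{x\}$. The group $D$ contains $\iota_{Z'}(x)=C_a(x)C_b(x)$, and also its conjugate $\iota_{Z'}(xw)$ by $R_x(w)$. So it contains $\iota_{Z'}(w)=\iota_Z(w)C_x(w)$, and therefore $\iota_Z(w)$. Thus all generators of the form $C_a(b)$ commute with each other in $Q$.

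Now let $t=R_b([a,c])$, where $a,b,c\in O$ are distinct, and put $R=R_b(c)\in\Aut(F(O))$. By \eqref{conj},
$$R^{-1}C_c(a)R=R_b(c^{-1}a^{-1}ca)\,C_c(a),\qquad R\,C_a(b)R^{-1}=C_a(b)C_a(c).$$
Since $R_b(\gamma_3F_b)\subseteq\Lambda_b$, the first element equals $t^{-1}C_c(a)$ in $Q$. The second commutes with $C_c(a)$ in $Q$. Conjugating by $R^{-1}$, we see that $C_a(b)$ commutes with $t^{-1}C_c(a)$, and hence with $t$. So every $C_a(b)$ is central in $Q$. The center is invariant under $R$, so $t^{-1}C_c(a)$ is central, and so is $t$. Thus $Q$ is abelian.

\emph{Finite rank.} Generate $A_m$ by the $R_x(y)$ and the inversions. Generate $D_m$ by these and the copies of elements of $S$, and $G_m$ by the generators of $A_m$ and the Magnus generators. Each of these generators involves at most three unmarked letters. Up to permutations of $X$, there are therefore only finitely many statements of the forms
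$$g^{\pm1}sg^{\mp1}\in D,\qquad [g,g']\in D,$$
where $g,g'$ are generators of $G$ and $s$ is a generator of $D$. Each is witnessed by a word involving finitely many letters. The same is true of the inclusion $S\subseteq D'$. For large $m$, all these statements consequently hold inside $G_m$, with $D_m$ in place of $D$. \qed

\end{document}
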